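# Turing complete Beltrami fields on the flat torus and the round sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cardona, Miranda and Peralta-Salas constructed a Turing complete Beltrami field in Euclidean space and left open whether one exists on the flat torus. We construct such fields on the flat $\mathbb T^3$ and on the round $\mathbb S^3$. The simulation is step by step, inputs are explicit points with dyadic coordinates, and halting means entering one fixed box. On $\mathbb T^3$ the field is a trigonometric polynomial with rational coefficients, translated by one computable number. Its lift is a bounded Turing complete Beltrami field on $\mathbb R^3$.

## 1. Introduction

A *Beltrami field* satisfies $\operatorname{curl}u=\lambda u$ with a constant $\lambda\ne0$. It is a steady solution of the unforced Euler equations. Following [1], a vector field is *Turing complete* if, given a Turing machine, an input and a finite output pattern, one can compute a point $p$ and an open set $U$ with this property: the forward trajectory of $p$ meets $U$ exactly when the machine halts with an output matching the pattern.

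### Previous results

- Cardona, Miranda and Peralta-Salas [1] constructed a Turing complete Beltrami field on Euclidean $\mathbb R^3$. Their proof needs non-compactness. The field has infinite energy, is not known to be bounded, and is not given in closed form.
- On the flat torus, [1] simulates only tape-bounded machines, with $\lambda\to\infty$ as the tape grows. Turing completeness on $\mathbb T^3$ is explicitly left open in [1, §6.1].
- Steady flows that compute on compact manifolds were constructed in [2, 3, 4]; see also the survey [5]. In these works the metric is adapted to the flow.
- A recent preprint [6] obtains universal computation on the flat torus for the *forced* Navier–Stokes equations, using a smooth force built from the machine.

To my knowledge, no Turing complete Beltrami field was known on a closed manifold with a prescribed metric.

### New results

On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ we use the standard coordinates $(x,y,z)$. On $\mathbb S^3\subset\mathbb C^2$, away from $\zeta_1\zeta_2=0$, we use
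$$x=3\arg\zeta_1+\arg\zeta_2,\qquad y=\arg\zeta_1,\qquad z=|\zeta_2|^2-|\zeta_1|^2 .$$
In both cases translation in $x$ is an isometry. So if $u$ is a Beltrami field, then so is $u_\theta(x,y,z)=u(x+\theta,y,z)$. We write $\mathbb N=\{1,2,\dots\}$.

**Theorem 1.** *On the flat $\mathbb T^3$, and on the round $\mathbb S^3$, there are a computable Beltrami field $u$, a rational $r>0$ and $M,N\in\mathbb N$ with the following property. Put*
$$a_n=2^{-Nn(n+2)},\qquad p_n=(a_n,0,2^{-M}),$$
$$U_n=\{|x-a_n|<a_n/4,\ |y|<a_n^2,\ |z|<r\}.$$
*For every computable map $\Delta:\mathbb N\to\mathbb N$ there is a computable real $\theta$ such that, for every $n$, the successive visits of the $u_\theta$-trajectory of $p_n$ to these disjoint boxes are exactly*
$$U_n,\ U_{\Delta(n)},\ U_{\Delta^2(n)},\ \dots$$
*In particular, for some computable $\theta$ the field $u_\theta$ is Turing complete, with the same halting set $U_1$ for all machines, inputs and patterns.*

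*On $\mathbb S^3$ the eigenvalue is $8$. On $\mathbb T^3$ it is $13$, and for any sufficiently small rational $\varepsilon>0$ one can take*
$$
\begin{aligned}
u={}&\begin{pmatrix}\cos13z+12\sin13z-\cos12x\cos5z\\ 12\cos13z-\sin13z+\frac{13}5\cos12x\sin5z\\ -\frac{12}5\sin12x\sin5z\end{pmatrix}\\
&+\varepsilon\begin{pmatrix}39\cos12x\cos3y\sin4z-48\sin12x\sin3y\cos4z\\ 12\cos12x\cos3y\cos4z+156\sin12x\sin3y\sin4z\\ 153\cos12x\sin3y\sin4z\end{pmatrix}.
\end{aligned}\tag{1}
$$

**Corollary 2.** *Let $u_\theta$ be a Turing complete translate of (1).*

(a) *Its lift to Euclidean $\mathbb R^3$ is a Turing complete Beltrami field, bounded together with all its derivatives.*

(b) *For any viscosity $\nu>0$, the Navier–Stokes flow on $\mathbb T^3$ that starts from rest under the time-independent force $169\nu u_\theta$ has the same particle paths as $u_\theta$.*

*Proof.* For (a), use the sets $U_n+2\pi\mathbb Z^3$. For (b), the solution is $(1-e^{-169\nu t})u_\theta$, and the scalar factor has infinite time integral. ∎

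**Scope.** As in [1], the field is produced by an algorithm that runs longer and longer finite computations. In [1] these determine the shape of the field; here they determine the digits of $\theta$. The points and boxes do not depend on $\Delta$, so they contain no information about the computations. The constants $\varepsilon,r,M,N$ are not evaluated numerically, and no efficiency is claimed.

Unlike in [1], the points $p_n$ cannot be replaced by open sets. This is unavoidable on a compact manifold: if $n$ is not $\Delta$-periodic, Poincaré recurrence shows that the points of $U_n$ with the stated itinerary form a null set.

**Method.** As in [1], we start from an invariant surface. Ours is a torus carrying a semistable periodic orbit, and the computation takes place beside it. We derive a separatrix map in the tradition of Zaslavsky and Chirikov; see [8] for the analogue near a non-split hyperbolic separatrix. Its expansion tends to infinity at the torus, so steering one trajectory uses only a sparse set of digits of $\theta$. We interleave these sets for infinitely many trajectories. Programming a single orbit through a computable parameter appears, for the logistic family, in [7].

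## 2. A dynamical criterion

Let $u=(u^x,u^y,u^z)$ be a real-analytic field on $\mathbb T^2\times(-1,1)$ that preserves $dx\,dy\,dz$. Assume that $u^z=0$ and $u^y>0$ on $\{z=0\}$, and that $u$ is $L$-periodic in $x$, where $L=\pi/6$ or $L=2\pi$.

Lift $x$ to $\mathbb R$. Let $P=(P_1,P_2)$ be the return map from $y=0$ to $y=2\pi$, defined for small $|z|$, and put $f(x)=P_1(x,0)$. We assume:

- **(H1)** $f(x)=x+\alpha x^2+O(x^3)$ with $\alpha>0$, and $f(x)>x$ on $(0,L)$.
- **(H2)** $\partial_zP_1(0,0)>0$.
- **(H3)** The function $\mu(x)=\lim_{n\to\infty}\ln (f^{2n})'(f^{-n}x)$ takes both signs on $(0,L)$.

Condition (H3) expresses that the Mather invariant of $f$ is nontrivial. To describe $\mu$ we use two classical facts about an analytic germ as in (H1).

- The germ is the time-one map of a $C^\infty$ field $\xi(x)\partial_x$, with $\xi=\alpha x^2+O(x^3)$ (Takens [9]).
- On each side of $0$ there is an analytic Fatou coordinate $\Phi$, with $\Phi\circ f=\Phi+1$ and $\Phi'(x)\sim1/(\alpha x^2)$ [10, §10].

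The function $\Phi'\xi$ is $f$-invariant and tends to $1$ at $0$, so it equals $1$. Hence $\xi$ is analytic away from $0$.

Using the rule $\xi_\pm\circ f=f'\xi_\pm$, extend $\xi|_{x>0}$ to a function $\xi_+$ on $(0,L)$, and extend $\xi(\cdot-L)|_{x<L}$ to a function $\xi_-$ on $(0,L)$. Both are positive and analytic. For $x_n=f^n(x)$ we have
$$x_{-n}\sim\frac1{\alpha n}\sim L-x_n,\qquad \frac{\xi_+(x)}{\xi_-(x)}=(f^{2n})'(x_{-n})\,\frac{\xi(x_{-n})}{\xi(x_n-L)}\tag{2}$$
for large $n$. So the limit in (H3) exists, and $\mu=\ln(\xi_+/\xi_-)$.

**Theorem 3.** *Assume (H1)–(H3). For every sufficiently small rational $r>0$ there are $M,N\in\mathbb N$, with $N$ as large as desired, such that the following holds. Let $W=\{|x|<r,\ y=0,\ |z|<r\}$, and let $(I_{n,l})_{n,l\ge1}$ be any family of nonempty open subintervals of $(-r,r)$. Then there is $\theta$ such that, for every $n$:*

- *the forward $u_\theta$-trajectory of $p_n$ stays in $0<z<r$;*
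- *it returns to $W$ infinitely often, and its $l$-th return has $x\in I_{n,l}$.*

*If $u$ is computable and the intervals have rational endpoints computable from $(n,l)$, then $\theta$ can be chosen computable.*

*Proof of Theorem 1 from Theorem 3.* Section 3 verifies the hypotheses for the two fields. Take $r$ so small that $u^y>0$ and $|u^x/u^y|\le C_0$ on $|z|\le r$. Take $N$ so large that $2a_1<r$ and $8C_0a_1<1$. Apply Theorem 3 with $I_{n,l}=(\frac78a_m,\frac98a_m)$, where $m=\Delta^l(n)$.

Each prescribed return gives one visit to the corresponding box $U_m$. Conversely, a visit to $U_m$ belongs to a pass that crosses $y=0$ with $|x-a_m|<a_m/2$. These intervals are disjoint and lie in $(-r,r)$. So the only visits are the initial one and the prescribed ones.

For Turing completeness, number effectively by the integers $n\ge2$ all triples (machine, configuration, output pattern). On a non-halting configuration, let $\Delta$ perform one step. Let $\Delta$ send halting configurations that match the pattern to $1$, and fix everything else. Then the trajectory of $p_n$ meets $U_1$ exactly when the machine halts with a matching output. ∎

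## 3. The two Beltrami fields

We verify (H3) by a Melnikov calculation.

**Lemma 4.** *Let $F_\varepsilon(x,y)$ be analytic in $(\varepsilon,x,y)$, $L$-periodic in $x$ and $2\pi$-periodic in $y$, with*
$$F_\varepsilon(0,y)=0,\qquad\int_0^{2\pi}\partial_xF_\varepsilon(0,y)\,dy=0 .$$
*Suppose that $F_0=F_0(x)$ is even and positive on $(0,L)$, with $F_0''(0)>0$. Use a primitive $q$ of $1/F_0$ as a coordinate on $(0,L)$, and put $\Gamma(q,y)=\partial_\varepsilon F_\varepsilon|_{\varepsilon=0}/F_0$. Then the return map of $dx/dy=F_\varepsilon$ satisfies (H1) for small $\varepsilon$, and*
$$\lim_{\varepsilon\to0}\frac{\mu_\varepsilon}{\varepsilon}=\mathcal M(q):=\lim_{n\to\infty}\int_{-2\pi n}^{2\pi n}\partial_q\Gamma(q+y,y)\,dy .$$

*Proof.* We have $f_\varepsilon(0)=0$, $f_\varepsilon'(0)=1$ and $f_\varepsilon\to f_0$ in $C^2$. This gives (H1).

Since $F_0$ is even, $q$ has no logarithmic term. It has simple poles with equal residues at $0$ and $L$. The function $(F_\varepsilon-F_0)/(\varepsilon F_0)$ also has at most simple poles there, with equal residues. Therefore
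$$dq/dy=1+\varepsilon\,\omega_\varepsilon(y)\,q+\varepsilon R_\varepsilon(q,y),$$
where $\omega_\varepsilon$ has mean zero and $R_\varepsilon$ is analytic in $x\in[0,L]$. In particular $|R_\varepsilon|\le C$ and $|\partial_qR_\varepsilon|\le C/(1+q^2)$.

For small $\varepsilon$, the quantity $q\exp(-\varepsilon\int_0^y\omega_\varepsilon)$ has derivative at least $1/2$ along solutions. So for a fixed initial value, $|q(y)|\ge|y|/3-C$. The variational equation gives
$$\ln(f^{2n})'(x_{-n})=\ln\frac{F_0(x_n)}{F_0(x_{-n})}+\varepsilon\int_{-2\pi n}^{2\pi n}\partial_qR_\varepsilon(q(y),y)\,dy .$$
The first term tends to $0$ by (2). Let $n\to\infty$, divide by $\varepsilon$, and apply dominated convergence. ∎

Thus (H3) holds for small $\varepsilon>0$ whenever $\mathcal M$ takes both signs.

### The flat torus

Suppose $\psi(x,y)$ satisfies $-\psi_{xx}-\psi_{yy}=(169-m^2)\psi$ with $m\neq0$. Direct differentiation shows that
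$$\cos mz\,(\psi_x,\psi_y,0)+\frac{\sin mz}{m}\big(13\psi_y,\,-13\psi_x,\,(169-m^2)\psi\big)$$
is a Beltrami field with eigenvalue $13$. The field (1) is the sum of the cases
$$(\psi,m)=(-\tfrac1{12}\sin12x,\ 5),\qquad(\psi,m)=(4\varepsilon\cos12x\sin3y,\ 4)$$
and of the Beltrami field $(\cos13z+12\sin13z,\ 12\cos13z-\sin13z,\ 0)$.

It is tangent to $z=0$, where
$$\frac{dx}{dy}=F_\varepsilon=\frac{1-\cos12x-48\varepsilon\sin12x\sin3y}{12(1+\varepsilon\cos12x\cos3y)} .$$
Lemma 4 applies with $L=\pi/6$, because $\partial_xF_\varepsilon(0,y)$ is odd in $y$. With $q=-\cot6x$ we find
$$\Gamma=48q\sin3y-\cos3y+\frac{2\cos3y}{1+q^2},$$
$$\mathcal M(q)=6\int_{\mathbb R}\frac{\sin3y\,dy}{1+(q+y)^2}=-6\pi e^{-3}\sin3q .$$
This proves (H1) and (H3). For $\varepsilon=0$, the linearized equations along $x=z=0$ are $dx/dy=13z$ and $dz/dy=0$. So (H2) holds for small $\varepsilon$.

### The round sphere

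Put $\phi_i=\arg\zeta_i$ and $Z=-z$. The metric is
$$\tfrac{1+Z}2\,d\phi_1^2+\tfrac{1-Z}2\,d\phi_2^2+\tfrac{dZ^2}{4(1-Z^2)},$$
and we orient $\mathbb S^3$ by the volume form $\frac14\,d\phi_1\wedge d\phi_2\wedge dZ$. With $\vartheta=m\phi_1+n\phi_2$, let $u_{mn}$ be the field dual to
$$(1+Z)^{m/2}(1-Z)^{n/2}\Big[(A\,d\phi_1+B\,d\phi_2)\cos\vartheta+\frac{C\sin\vartheta}{1-Z^2}\,dZ\Big],$$
where $A,B,C$ are functions of $Z$. Put $\mathcal L=(1-Z^2)\partial_Z+\frac12\big(m-n-(m+n)Z\big)$. The equation $\operatorname{curl}u_{mn}=8u_{mn}$ becomes
$$nA-mB=8C,\qquad nC-\mathcal LB=4(1-Z)A,\qquad\mathcal LA-mC=4(1+Z)B .$$
Substitution verifies the following solutions.

| $(m,n)$ | $A$ | $B$ | $C$ |
|---|---|---|---|
| $(0,0)$ | $1-4Z-10Z^2+\frac{20}3Z^3+\frac{35}3Z^4$ | $-A(-Z)$ | $0$ |
| $(3,1)$ | $3+Z-14Z^2$ | $1-13Z+14Z^2$ | $5Z-7Z^2$ |
| $(1,1)$ | $1+4Z-5Z^2-\frac{28}3Z^3$ | $A(-Z)$ | $Z-\frac73Z^3$ |

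These fields are bounded near the circles $Z=\pm1$, which have codimension two. Hence they solve the equation on $\mathbb S^3$ in the sense of distributions, and they are analytic by elliptic regularity.

Take $u=u_{00}-\Lambda u_{31}+\varepsilon u_{11}$ with $\Lambda$ near $1/5$, and $L=2\pi$. This field is tangent to $z=0$, where $u^y>0$ and
$$\frac{dx}{dy}=F=\frac{2-10\Lambda\cos x+4\varepsilon\cos(x-2y)}{1-3\Lambda\cos x+\varepsilon\cos(x-2y)} .$$
At $(\Lambda,\varepsilon)=(\frac15,0)$, the linearized equations along $x=z=0$ are $dx/dy=46z$ and $dz/dy=0$. This gives (H2) for nearby parameters.

At the same parameter values, $f(0)=0$, $\partial_\Lambda f(0)=-50\pi$ and $\partial_\varepsilon f(0)=0$. So there is an analytic function $\Lambda(\varepsilon)=\frac15+O(\varepsilon^2)$ for which $f(0)=0$. We use this $\Lambda$. For small rational $\varepsilon$ it is computable by bisection. The symmetry $F(-x,-y)=F(x,y)$ gives $f^{-1}(x)=-f(-x)$, and hence $f'(0)=1$.

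The periodic solution through $0$ is $\bar x(y)=5\varepsilon\sin2y+O(\varepsilon^2)$. Replacing $x$ by $x-\bar x(y)$ leaves $f$ unchanged and puts the equation in the form required by Lemma 4. With $s=-\cot(x/2)$, we obtain
$$\frac1{F_0}=\frac{4+s^2}{10},\qquad q=\frac{s+3\arctan s}5,\qquad\Gamma=\operatorname{Re}\big(k(q)e^{-2iy}\big),$$
where
$$k=k_0-(\partial_q-2i)\frac{5i}{F_0},\qquad k_0=e^{ix}\,\frac{4/F_0-1}{1-\frac35\cos x}.$$
Hence $\mathcal M(q)=\operatorname{Re}(e^{2iq}\mathcal I)$, where
$$\mathcal I=\int_{\mathbb R}\big(k'(q)-k'(\infty)\big)e^{-2iq}\,dq .$$
This integral converges absolutely by the proof of Lemma 4. It remains to show that $\mathcal I\ne0$.

In the variable $s$, the integrand is a rational function times $e^{-2iq(s)}$. Bend the two ends of the contour vertically downwards, beyond all singularities. The integrand then decays exponentially, so exact differentials integrate to zero. On this contour,
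$$\mathcal I=2i\int k_0e^{-2iq}\,dq=-\frac i5\int(3+2s^2)\Big(\frac{1+is}{1-is}\Big)^{2/5}e^{-2is/5}\,ds .$$
Collapse the contour onto the cut $s=-i\sigma$, $\sigma\ge1$. This shows that $\mathcal I$ is a nonzero multiple of
$$\int_1^\infty(3-2\sigma^2)\Big(\frac{\sigma+1}{\sigma-1}\Big)^{2/5}e^{-2\sigma/5}\,d\sigma .$$
On $(1,\frac54]$ the integrand is at most $\frac32(\sigma-1)^{-1/2}$, so this part contributes at most $\frac32$. Beyond $\frac54$ the integrand is negative, and $[3,4]$ contributes at most $-15e^{-8/5}<-2$. Thus $\mathcal I\ne0$, which proves (H3).

## 4. Passing the semistable orbit

We now prove Theorem 3. From here on $\log=\log_2$, and $O_1$ denotes a bound on a function together with its first derivatives.

Put $w=\int_0^zu^y(x,0,z')\,dz'$. Conservation of flux shows that $P$ preserves $dx\wedge dw$. Hence
$$P(x,w)=\big(f(x)+O(w),\ w/f'(x)+O(w^2)\big),\qquad\beta:=\partial_wP_1(0,0)>0 .$$
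By (H1) and (H2), $P$ moves every point with small $w>0$ to the right. We call the intervals $(kL,(k+1)L)$ *cells*, and identify them with $(0,L)$ by translation.

In a cell, define coordinates $(\varphi,v)$ and a function $h$ by
$$\varphi(x)=\int_{L/2}^x\frac{dx'}{\xi_+(x')},\qquad v=-\tfrac14\log\big(w\,\xi_+(x)\big),\qquad h(\varphi(x))=\tfrac14\log\frac{\xi_+(x)}{\xi_-(x)} .$$
The function $h$ is analytic and $1$-periodic, and it takes both signs by (H3). Over any compact part of a cell,
$$P(\varphi,v)=(\varphi+1,v)+O_1(2^{-4v}).\tag{3}$$

We attach a single pair of values to each crossing of a cell. Fix a computable $\chi\in C_c^\infty(0,L)$, $\chi\ge0$, equal to $1$ where $|\varphi|\le1$. Let $(x^k,w^k)$ be the successive points of the crossing, with coordinates $(\varphi^k,v^k)$. Average $\varphi^k-k$ and $v^k$ with the weights $\chi(x^k)$. We call the results the *phase* (in $\mathbb R/\mathbb Z$) and the *depth* of the orbit in that cell.

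These depend smoothly on the initial point. By (3), they differ by $O_1(2^{-4v})$ from the coordinates $(\varphi\bmod1,\ v)$ of any orbit point over a fixed compact part of the cell.

**Lemma 5.** *There is $c>0$ with the following property. Let $J_0\subset(0,L)$ be a compact interval containing $\operatorname{supp}\chi$. Consider a point over $J_0$ with coordinates $(\varphi,v)$, where $v$ is large. Its orbit passes beyond $L+J_0$, and until then $0<w=O(2^{-2v})$. Its phase $\hat\varphi$ and depth $\hat v$ in the next cell satisfy*
$$\hat v=v+h(\varphi)+O_1(2^{-v}),\qquad d\hat\varphi=-c\,2^{\hat v}\,d\hat v+O(1).\tag{4}$$
*Here $O(1)$ is a combination of $d\varphi$ and $dv$ with bounded coefficients.*

By the preceding paragraph, (4) also holds when $(\varphi,v)$ denotes the phase and depth in the first cell.

*Proof.* **Step 1: an interpolating Hamiltonian.** Translate the fixed point $(L,0)$ to the origin. We use the standard formal interpolation of a unipotent map.

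Since $DP(0)$ is unipotent, $P$ acts unipotently on each space of jets. The logarithms of these actions define a formal vector field, whose flow has coefficients polynomial in time. This flow preserves area and the line $w=0$ at integer times, hence at all times. On $w=0$ its generator is the Taylor series of $\xi$, by uniqueness of the logarithm.

By Borel's lemma there is therefore a smooth function
$$H=w\,\xi(x)+w^2H_2(x,w),\qquad H_2(0,0)=\beta/2,$$
such that the time-one map $\Psi$ of the field $(H_w,-H_x)$ has the same Taylor series as $P$. The map $Q=\Psi^{-1}\circ P$ preserves area and fixes $w=0$ pointwise. So
$$Q(x,w)=(x+wR_1,\ w+w^2R_2),\tag{5}$$
with $R_1,R_2$ smooth and flat at the origin.

**Step 2: time and energy.** Fix a small $x_0>0$. We work where $|x|\le2x_0$, $w>0$ is small, and $E:=H$ is small. Put $\rho=(x^2+w)^{1/2}$. Taylor expansion gives
$$H_w\asymp H/w\asymp\rho^2,\qquad\rho^4\asymp x^4+E,$$
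$$H_w^2=\alpha^2x^4+2\beta E+O(\rho^5),\qquad H_{ww}=\beta+O(\rho).$$
Use the coordinates $(x,\ell)$, where $\ell=\ln E$. Their coordinate vector fields are $\partial_x-(H_x/H_w)\partial_w$ and $(H/H_w)\partial_w$, and both have bounded coefficients.

Integrating along level curves of $H$, define
$$\tau(x,\ell)=\int_{-x_0}^x\frac{dx'}{H_w},\qquad T(\ell)=\tau(x_0,\ell).$$
Then $\Psi(\tau,\ell)=(\tau+1,\ell)$.

We have $\partial_\ell^i(1/H_w)=O(\rho^{-2})$ for $i\le2$, and $\int\rho^{-2}dx=O(E^{-1/4})$. Thus $\tau,\tau_\ell,\tau_{\ell\ell}=O(E^{-1/4})$, while $\tau_x,\tau_{x\ell},\tau_{xx}=O(\rho^{-3})$. Also,
$$
\begin{aligned}
T'(\ell)&=-E\int_{-x_0}^{x_0}\frac{H_{ww}}{H_w^3}\,dx
=-E\int_{-x_0}^{x_0}\Big(\frac{\beta}{(\alpha^2x^4+2\beta E)^{3/2}}+O(\rho^{-5})\Big)dx\\
&=-c_0E^{-1/4}+O(1),
\end{aligned}\tag{6}
$$
with $c_0>0$, by rescaling $x$ by $E^{1/4}$.

**Step 3: the accumulated error.** Write $H=w\tilde H$, so that $\tilde H\asymp\rho^2$. By (5), both $(w\circ Q)/w-1$ and $\tilde H\circ Q-\tilde H$ are $w$ times a flat function.

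Since $w=E/\tilde H$, each of $x\circ Q-x$ and $\ell\circ Q-\ell$ is $E$ times a function that is $O(\rho^m)$ for every $m$, together with its derivatives. Hence $Q-\mathrm{id}=O_1(E\rho^m)$ in the coordinates $(x,\ell)$.

The bounds on $\tau$ now give $\tau\circ Q-\tau=O_1(E^{3/4})$ in these coordinates. Passing to derivatives in $(\tau,\ell)$ loses at most another factor $E^{-1/4}$. So
$$P(\tau,\ell)=(\tau+1,\ell)+O_1(E^{1/2}).$$
It follows that an orbit starting in $-x_0\le x\le-x_0/2$ reaches $x\ge x_0$ after $n=O(E^{-1/4})$ steps, during which $E$ changes by a bounded factor. Multiplying the Jacobian matrices gives, for this fixed $n$,
$$P^n(\tau,\ell)=(\tau+n,\ell)+O_1(E^{1/4}).\tag{7}$$

**Step 4: entry and exit.** The given point reaches $-x_0\le x\le-x_0/2$ in a bounded number of steps. There, as functions of the initial $(\varphi,v)$,
$$\tau=O_1(1),\qquad\ell=\ln(w\xi_-)+O_1(E)=-4\ln2\,\big(v+h(\varphi)\big)+O_1(E).$$
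In particular $E\asymp2^{-4v}$. At the exit point, in its own cell coordinates $(\hat\varphi,\hat v)$,
$$\ell=-4\ln2\;\hat v+O_1(E),\qquad\tau-T(\ell)=\hat\varphi+\text{const}+O_1(E).$$
By (6) and (7), $d\hat\varphi=O(E^{-1/4})$. So the two exit errors are $O_1(E^{3/4})$ as functions of the initial point.

Now (6) and (7) give (4), with $c=4c_0\ln2$. Replacing the exit coordinates by the phase and depth adds errors of the same size $O_1(E^{3/4})$. Finally, $w^2\le w\rho^2=O(E)$ gives the bound on $w$. ∎

## 5. Steering infinitely many orbits with one parameter

The $u_\theta$-trajectory of $p_n$ is the translate of the $u$-trajectory of $(\theta+a_n,0,2^{-M})$. We therefore study the $u$-orbits of the points $(t,0,2^{-M})$.

The orbit with $t=\theta$ is an auxiliary *carrier*, and has index $0$. Orbit $n$, with $t=\theta+a_n$, follows the carrier up to a prescribed cell and is steered separately after that.

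### 5.1 Constants and schedule

Put
$$g(t)=-\tfrac14\log\big(u^y(t,0,0)\,\xi_-(t)\big),\qquad b=h+\log(c|h'|).$$
The function $g$ is analytic. It is nonconstant, because $\xi_-(t)\to0$ as $t\to L$. Choose a rational $x_*\in(0,L)$ with
$$h(\varphi(x_*))>0,\qquad h'(\varphi(x_*))\ne0,\qquad g'(x_*)\ne0.$$

Since $\min h<h(\varphi(x_*))<\max h$, we can choose rationals $\delta>0$ and $0<\eta<1$, and a small power of two $\kappa$, such that the following hold for all small rational $r>0$.

- Let $A_+$ and $A_-$ be the closed arcs of radius $3\kappa$ centred at a maximum point and a minimum point of $h$, respectively. On $A_\pm$ we have $\pm(h-2\delta)>3\eta$, and $h'$ vanishes only at the centre.
- On $J=[x_*-3r,x_*+3r]\subset(0,L)$ we have $|h\circ\varphi-2\delta|<\eta/2$, $h'\circ\varphi\ne0$ and $g'\ne0$. Moreover, $g$ and $\varphi$ vary by less than $1/4$ on $J$.

By (3), a sufficiently deep orbit has at most one point over $J$ in each cell. If it has none, we call it *silent* in that cell. An orbit is silent whenever its phase lies in $A_+\cup A_-$.

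Fix an integer $B\ge1+\max|h-2\delta|$. We will choose large integers $K$, $G$ and $j_0$, **in this order**, with $12\mid j_0$ and $N:=\delta j_0^2\in\mathbb N$. Constants in $O(\cdot)$ may depend on $K$ and $G$, but not on $j_0$. The symbol $o(1)$ refers to $j_0\to\infty$ and is uniform in all other indices.

Number the cells consecutively, giving $(0,L)$ the number $j_0$. If $12\mid j$, then cell $j$ coincides with $(0,L)$ modulo $2\pi$. Let $\varphi_j(t)$ and $v_j(t)$ be the phase and depth in cell $j$. A dot denotes $d/dt$, and we put $s_j=\log|\dot\varphi_j|$. Roughly, $s_j$ is the position of the binary digit of $t$ that controls $\varphi_j$.

We will keep $v_j$ near $V_j$ and, for orbit $n$, keep $s_j$ near $S_{n,j}$. These are defined by
$$V_j=2\delta j+K,\qquad S_{0,j}=\delta(j^2-j_0^2)+\log\kappa,\qquad j_n=(n+1)j_0,$$
and, for $n\ge1$,
$$S_{n,j}=\begin{cases}S_{0,j},&j\le j_n,\\ S_{0,j}-G-\frac\delta2\big(1+\frac1n\big)(j-j_n-1),&j>j_n.\end{cases}$$
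Then $a_n=\kappa\,2^{-S_{0,j_n}}$. For $j>j_0$,
$$S_{n,j+1}-S_{n,j}=V_j-K+\delta-d,\tag{8}$$
where $0\le d\le\delta$ if $j\ne j_n$, and $d=G$ if $j=j_n$.

A *slot* is a pair $(n,j)$ with $n\ge0$ and $j>j_n$. We order the slots first by $j$, and for fixed $j$ in the order $(1,j),(2,j),\dots,(0,j)$. Let $D_{n,j}$ be the increase of $S$ from the slot $(n,j)$ to the next slot. For $n\ge1$ and $j>j_{n+1}$,
$$D_{n,j}=\frac\delta2\Big[\Big(1+\frac1n\Big)j_0+\frac{j-j_{n+1}-1}{n(n+1)}\Big].$$
For each slot with $n\ge1$ we also have $G\le S_{0,j}-S_{n,j}\le G+\delta(j-1)$. So for large $j_0$, and for $n\ge1$,
$$D_{0,j}\ge\delta j-G,\qquad G\le D_{n,j}\le G+\delta j,\qquad\lim_{j\to\infty}D_{n,j}=\infty.\tag{9}$$

### 5.2 Good intervals

Call a compact interval $I\subset J$ *$(n,j)$-good* if, on $I$ and for all $j_0<i\le j$,
$$|v_i-V_i|<B+\eta,\qquad-1<s_i-S_{n,i}<2K,\qquad|\dot v_i|<2^{-V_i/2}|\dot\varphi_i|,\tag{10}$$
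and if, whenever $12\mid i$, we have the sharper bounds
$$|v_i-V_i|<B,\qquad|s_i-S_{n,i}|<1.\tag{11}$$
By Lemma 5, $\varphi_{j+1}$ and $v_{j+1}$ are defined on such an interval.

Choose $M$ with $|M/4+g(x_*)-V_{j_0+1}|\le1/4$. On $J$, Lemma 5 gives
$$v_{j_0+1}=\tfrac M4+g+o(1),\quad\dot v_{j_0+1}=g'+o(1),\quad s_{j_0+1}=\tfrac M4+g+\log(c|g'|)+o(1).\tag{12}$$
So $s_{j_0+1}-S_{0,j_0+1}-K$ is bounded independently of $K$ and $G$. For large $K$, the interval $J$ is therefore $(0,j_0+1)$-good.

**Lemma 6.** *Let $I$ be $(n,j)$-good.*

(i) *Let $j_0<i\le j$. Wherever $|h'(\varphi_i)|$ exceeds a positive constant independent of $j_0$, the third inequality of (10) holds for $i+1$, and*
$$v_{i+1}=v_i+h(\varphi_i)+O(2^{-V_i/2}),\qquad s_{i+1}=s_i+v_i+b(\varphi_i)+O(2^{-V_i/2}).\tag{13}$$

(ii) *If $|I|\le6\cdot2^{-S_{n,j}}$, then $v_j$ and $s_j$ have oscillation $o(1)$ on $I$.*

(iii) *Let $\mathcal C$ be the union of $\varphi(J)$ and the parts of $A_\pm$ at distance at least $\kappa/4$ from their centres. Suppose that $K$ is large, $12\mid j$ and $j\ne j_n$. Wherever $\varphi_j\in\mathcal C$, the last two inequalities of (10) hold for $j+1$.*

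*Proof.* By (4) and (10),
$$\dot v_{i+1}=O(|\dot\varphi_i|),\qquad\dot\varphi_{i+1}=-c\,2^{v_{i+1}}\big(h'(\varphi_i)+O(2^{-V_i/2})\big)\dot\varphi_i .\tag{14}$$
Together with (4), this proves (i).

For $i<j$, (8) and (10) bound $s_{i+1}-s_i-v_{i+1}$ from below. By (14), $|h'(\varphi_i)|$ is then bounded below on $I$. So (13) applies, and $b'$ is bounded on $\varphi_i(I)$.

Under the length assumption in (ii), $\varphi_i$ has total variation $O(2^{S_{n,i}-S_{n,j}})$ on $I$. This is $O(2^{-V_i})$ for $i<j$, and $O(1)$ for $i=j$. Hence $v_i$ has oscillation $O(2^{-V_i/2})$ for all $i\le j$. Now sum (13), starting from (12). Since $|I|=o(1)$ and $\sum_{i>j_0}2^{-V_i/2}=o(1)$, we obtain (ii).

In case (iii), equations (8), (11) and (13) give
$$|s_{j+1}-S_{n,j+1}-K|\le2+B+\delta+\max_{\mathcal C}|b|.$$
We take $K$ larger than the right side. ∎

**Lemma 7 (steering).** *Let $K$ be large, and let $I$ be $(n,j)$-good with $4<2^{S_{n,j}}|I|<5$. Then $I$ contains an $(n,j+1)$-good interval $I'$ with $|I'|\ge\gamma\,2^{-S_{n,j}}$, on which $\varphi_j$ stays within $\kappa/4$ of the centre of one of $A_\pm$. The constant $\gamma>0$ depends only on $K$ if $j\ne j_n$, and only on $K$ and $G$ if $j=j_n$.*

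*Proof.* Let $t_*$ be the midpoint of $I$. Select $A_-$ if $v_j(t_*)\ge V_j$, and $A_+$ otherwise. On the selected arc, $h-2\delta$ has the correcting sign, and its modulus lies between $3\eta$ and $B-1$. By (4),
$$\varphi_j(t)\in\text{selected arc and }v_j(t)=v_j(t_*)+o(1)\quad\Longrightarrow\quad|v_{j+1}(t)-V_{j+1}|<B.\tag{15}$$

Put $Y=S_{n,j+1}-s_j(t_*)-v_j(t_*)$. By (8) and (10),
$$-d-3K-B-1\le Y\le\delta+B+2-K .$$
The function $b$ tends to $-\infty$ at the centre of the selected arc. So for large $K$ it takes the value $Y$ at distance less than $\kappa/8$ from the centre.

By compactness of the range of $Y$, there is an arc within $\kappa/4$ of the centre on which $|b-Y|\le1/2$, and whose length is bounded below. This lower bound depends on $K$, and it depends on $G$ only if $j=j_n$.

On $I$ we have $\frac12<2^{-S_{n,j}}|\dot\varphi_j|<2^{2K}$, so $\varphi_j$ winds monotonically at least twice around the circle. Let $I'$ be a subinterval that $\varphi_j$ maps onto the arc just found. It has the required length. On $I'$, Lemma 6(i), Lemma 6(ii) and (15) give both (10) and (11) for $j+1$. ∎

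Now fix $K$. Put $c_1=\frac16\min_J\varphi'$, and choose $G$ so that
$$\gamma(K)\,2^G>5,\qquad c_1\,2^{G/2}>5.\tag{16}$$
Finally take $j_0$ large. None of these choices depends on the intervals $I_{n,l}$.

### 5.3 The induction

We process the slots in order while shrinking a compact interval $\Theta\subset(x_*-r,x_*+r)$ with rational endpoints. Before each slot $\sigma$ we require the following.

- **(I1)** $4<2^{S_\sigma}|\Theta|<5$.
- **(I2)** If $(0,j)$ is the carrier's first unprocessed slot, then $\Theta+[0,2^{-S_{0,j}}]$ is $(0,j)$-good.
- **(I3)** Suppose that $n\ge1$ and that $(0,j_n)$ has been processed. If $(n,j)$ is the first unprocessed slot of orbit $n$, then $\Theta+a_n$ is $(n,j)$-good.

Since $J$ is $(0,j_0+1)$-good, these conditions can be met at the first slot. Goodness passes to subintervals, so at each slot only the orbits being moved need attention.

At a slot $(n,j)$ with $n\ge1$, let $I_{n,l}$ be the first target that orbit $n$ has not yet hit. Call the slot a *signal* if
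$$12\mid j\qquad\text{and}\qquad|I_{n,l}|>2^{-D_{n,j}/2}.$$

**Case 1: $n\ge1$, and the slot is not a signal.** Apply Lemma 7 to $\Theta+a_n$. By (9) and (16), the interval $I'-a_n$ contains a new $\Theta$ satisfying (I1). Orbit $n$ is silent in cell $j$.

**Case 2: the slot is a signal.** Let $\theta_*$ be the midpoint of $\Theta$, and let $I^*$ be the closed middle third of $I_{n,l}$. Choose $I'\subset\Theta+a_n$ that $\varphi_j$ maps onto the arc $\varphi(\theta_*+I^*)$. By (11) and (16),
$$|I'|\ge c_1|I_{n,l}|\,2^{-S_{n,j}}>5\cdot2^{-S_{n,j}-D_{n,j}} .$$
On $I'$ we have $|v_{j+1}-V_{j+1}|<B+\eta/2+o(1)$. Since $12\nmid j+1$, Lemma 6(iii) shows that $I'$ is $(n,j+1)$-good. Choose the new $\Theta$ inside $I'-a_n$, satisfying (I1).

By (3), orbit $n$ has a point in cell $j$ whose $x$-coordinate is within $O(2^{-V_j})$ of $\theta_*+I^*$. By (I1) and (8), also $|\theta-\theta_*|=O(2^{-V_j})$ for all $\theta\in\Theta$. Both errors are $o(|I_{n,l}|)$, because $|I_{n,l}|>2^{-(G+\delta j)/2}$. So this point satisfies $x-\theta\in I_{n,l}$ modulo $2\pi$, and the target is hit.

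**Case 3: the slot is $(0,j)$, and $j$ is not of the form $j_n$.** Apply Lemma 7 to $\Theta$. This gives a $(0,j+1)$-good interval $\Theta'$ whose orbits are all silent in cell $j$.

Since $D_{0,j}\ge\delta j_0-G$ is large, we can choose the new $\Theta$ in the left half of $\Theta'$, satisfying (I1) and
$$\Theta+[0,2^{-S_{0,j+1}}]\subset\Theta'.$$
This gives (I2). Every orbit $m$ with $j_m>j$ is silent in cell $j$, because $a_m\le2^{-S_{0,j+1}}$.

**Case 4: the slot is $(0,j)$ with $j=j_n$.** Here orbit $n$ leaves the carrier. By (I2), $\Theta+a_n$ is $(n,j)$-good. Lemma 7 gives $\Theta'\subset\Theta$ such that $\Theta'+a_n$ is $(n,j+1)$-good. Orbit $n$ is then silent in cell $j$.

Since $12\mid j$ and $a_n=\kappa\,2^{-S_{0,j}}$, the bound (11) gives
$$\kappa/2<|\varphi_j(\theta+a_n)-\varphi_j(\theta)|<2\kappa\qquad(\theta\in\Theta').$$
So $\varphi_j(\theta)$ lies in the arc $A_\pm$ selected in Lemma 7, at distance at least $\kappa/4$ from its centre.

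Apply Lemma 6(ii) to $\Theta+[0,2^{-S_{0,j}}]$. It shows that (15) applies to these $\theta$ as well. Together with Lemma 6(iii) for the carrier, this proves that $\Theta'$ is $(0,j+1)$-good. Its orbits are silent in cell $j$. Now finish as in Case 3. The dependence of $\gamma$ on $G$ does no harm, because $j_0$ was chosen after $G$.

This completes the induction. The intervals $\Theta$ shrink to a point $\theta$.

By (9), every orbit $n\ge1$ has infinitely many signals, so it hits $I_{n,1},I_{n,2},\dots$ in order. In all its other cells $j>j_0$ it is silent. In the initial cell, its only point over $J$ is the starting point. Since $\theta+(-r,r)\subset J$, the trajectory has no other returns to $W$.

Finally, all depths exceed $V_{j_0}-B-1$. Lemma 5 and the invariance of $z=0$ then keep the trajectories in $0<z<r$ when $j_0$ is large. This proves the existence statement of Theorem 3.

### 5.4 Computability of $\theta$

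We use standard facts of computable analysis [11]. The finitely many rational constants chosen above are part of the algorithm.

If $u$ is computable, then so are $P$, $f$ and their derivatives. Invariance of $\xi_+$ and (2) give
$$\xi_+(x)=\frac{f(f^{-n}x)-f^{-n}x}{(f^{-n})'(x)}+O(1/n),$$
uniformly on a fixed compact interval containing $J$ and $\operatorname{supp}\chi$ in its interior. So $\xi_+$ is computable there. Its derivative is computable by difference quotients, since $\xi_+''$ is bounded. Hence $\varphi_j$, $v_j$ and their $t$-derivatives are computable, uniformly in $j$, by following the orbit until it has crossed cell $j$.

At each slot we can decide which of the four cases applies. The requirements on the new $\Theta$ are (I1)–(I3), together with the stated silence or target hit in cell $j$. In Cases 3 and 4, silence is required on all of $\Theta+[0,2^{-S_{0,j+1}}]$.

These are finitely many open conditions on finite orbit segments. They are expressed by strict inequalities between computable functions, and are required on compact intervals. They are therefore semidecidable.

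Test all rational subintervals in parallel, and take the first one that is verified. Section 5.3 uses only (I1)–(I3) to produce such an interval, so the search always terminates. We obtain a computable nested sequence of rational intervals whose lengths tend to zero. Hence $\theta$ is computable. This proves Theorem 3, and with it Theorem 1. ∎

## References

1. R. Cardona, E. Miranda, D. Peralta-Salas, *Computability and Beltrami fields in Euclidean space*, J. Math. Pures Appl. 169 (2023), 50–81; arXiv:2111.03559.
2. R. Cardona, E. Miranda, D. Peralta-Salas, F. Presas, *Constructing Turing complete Euler flows in dimension 3*, Proc. Natl. Acad. Sci. USA 118 (2021), e2026818118.
3. R. Cardona, *Hydrodynamic and symbolic models of computation with advice*, arXiv:2301.11820.
4. S. Dyhr, Á. González-Prieto, E. Miranda, D. Peralta-Salas, *Turing complete Navier–Stokes steady states via cosymplectic geometry*, arXiv:2507.07696.
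5. R. Cardona, E. Miranda, D. Peralta-Salas, *Towards a Fluid computer*, arXiv:2405.20999.
6. OpenAI, *Universal computation with eventually stationary Navier–Stokes forcing*, preprint, September 2026, github.com/openai/math.
7. C. Rojas, M. Yampolsky, *The computational capacity of the Logistic family*, arXiv:2611.03028.
8. A. Katok, R. Krikorian, *On the accumulation of separatrices by invariant circles*, arXiv:2109.10137.
9. F. Takens, *Normal forms for certain singularities of vectorfields*, Ann. Inst. Fourier 23 (1973), no. 2, 163–195.
10. J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.
11. K. Weihrauch, *Computable Analysis*, Springer, 2000.
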